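\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{stmaryrd}
\usepackage{paralist}
\usepackage{xspace}

\newcommand{\sem}[1]{\llbracket #1 \rrbracket}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ser}{\QQ\langle\!\langle\Sigma\rangle\!\rangle}
\newcommand{\Pol}{\QQ\langle\Gamma\rangle}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\step}[1]{\xrightarrow{#1}}
\newcommand{\dpda}{\textsc{dpda}\xspace}
\newcommand{\dpdas}{\textsc{dpda}s\xspace}

\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{algo}{Algorithm}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\title{Deciding Regularity of Deterministic Pushdown Automata in Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

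\begin{document}
\maketitle

\begin{abstract}
Polynomial space suffices to decide whether a deterministic pushdown automaton
accepts a regular language. The best previous bound, due to Valiant (1975), is
doubly exponential time. We avoid the minimal finite automaton and use a partial
normal form instead. It writes every stack as a rational linear combination of
stacks of polynomial height.
\end{abstract}

\section{Introduction}

Deterministic pushdown automata (\dpdas) model parsers, recursive programs and
monitors for structured input. Such a device may use a stack for a task that
needs only finite memory. Take a monitor that pushes a log of bits and then
checks one claim about one of the last $k$ entries. For $k=3$ it accepts
\begin{center}
\texttt{01101?1}\qquad\texttt{01101??0}\qquad\texttt{01101???1}
\end{center}
where $i$ question marks address the $i$-th entry from the end. The stack is
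unbounded, but the language is regular. A deterministic finite automaton for it
needs at least $2^k$ states, because different choices of the last $k$ bits
allow different continuations. These choices are nevertheless linearly
dependent. If $R(u)$ is the characteristic function of the continuations
allowed after the log $u$, then
\[
R(u00)+R(u11)=R(u01)+R(u10).
\]

The \emph{regularity problem} asks whether a given \dpda accepts a regular
language. Stearns proved it decidable in 1967~\cite{Stearns}, and Valiant gave
a doubly exponential time bound in 1975~\cite{Valiant}. Both bound the size of
an equivalent finite automaton. This size can be doubly
exponential~\cite{MeyerFischer}, so a faster test cannot construct that
automaton. Whether a faster test exists has remained open, and Valiant's bound
is still the one quoted in~\cite{GollerParys}. We show that the problem is in
\textsc{Pspace}, and hence solvable in single exponential time. We do not prove
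a matching lower bound; the only one we know is \textsc{P}-hardness.

Our plan resembles the equivalence test of Boiret and Palenta for linear
tree-to-word transducers~\cite{BoiretPalenta}. The canonical form of those
transducers is too large to compute. They therefore normalize only the
periodic parts, which gives a small \emph{partial normal form}. To recognize
these parts, they build the normalized transducer as if periodicity held and
compare it with the original. Both steps have analogues for stacks.

In Section~\ref{sec_dpda} we let stack symbols act as matrices of formal power
series. The constant terms of these matrices record how the stack is erased
without reading input. If the language is regular, everything else vanishes
after polynomially many multiplications. In Section~\ref{sec_PNF} we therefore
normalize only with respect to the constant terms. We build the resulting
system as if the language were regular, and show that comparing it with a
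single step of the \dpda decides regularity.

\textbf{Related Work.}
Stearns and Valiant already separate stack segments that are erased silently
from those that consume input~\cite{Stearns,Valiant}. They shorten one stack to
one equivalent stack, whereas we use linear combinations. Shankar and Adiga
proposed a graph-based test, followed by a corrigendum~\cite{ShankarAdiga}.
Regularity is \textsc{NL}-complete for deterministic real-time one-counter
automata~\cite{BGJ}. For nondeterministic pushdown systems, finiteness up to
bisimilarity is decidable~\cite{Jancar}. G\"oller and Parys showed that
finiteness up to weak bisimilarity is \textsc{2-Exptime}-complete when the
$\varepsilon$-transitions are deterministic~\cite{GollerParys}. Equivalence of
\dpdas is decidable~\cite{Senizergues} and primitive
recursive~\cite{Stirling}, but we do not use it as a subroutine. Linear algebra
over the series of a \dpda goes back to S\'enizergues~\cite{Senizergues}.
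Counting dimensions over a division ring is the method of Harju and
Karhum\"aki for multitape automata~\cite{HarjuKarhumaki}.

\section{Preliminaries}\label{sec_prelim}

Let $\Sigma$ be a finite alphabet and $\varepsilon$ the empty word. A
\emph{series} assigns a rational coefficient to every word of $\Sigma^*$. With
addition and the concatenation product, the series form the ring $\Ser$. We
identify a language with the series that has coefficient $1$ on its words and
$0$ elsewhere. The \emph{constant term} of a series is its coefficient at
$\varepsilon$.

The \emph{order} $\ord f$ of a series $f$ is the length of a shortest word with
a non-zero coefficient, and $\ord 0=\infty$. The order of a vector or matrix is
the least order of its entries. We have $\ord(fg)\geq\ord f+\ord g$ and
$\ord(f+g)\geq\min(\ord f,\ord g)$.

The \emph{residuals} of a language $L$ are the languages
$u^{-1}L=\{z\mid uz\in L\}$. A language is regular if and only if it has
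finitely many residuals.

For a second alphabet $\Gamma$, we write $\Pol$ for the algebra of finite
rational linear combinations of words over $\Gamma$. For a two-sided ideal $I$
of $\Pol$, the ideal $I^k$ is spanned by the products of $k$ elements of $I$,
and $I^0=\Pol$.

We need two known facts. Their proofs, like all others, are in the appendix.

\begin{lemma}\label{lem_division}
The $\QQ$-algebra $\Ser$ is a subalgebra of a division ring $D$.
\end{lemma}

A \emph{linear system} with $N$ unknowns consists of a vector $o\in\QQ^N$ and
rational $N\times N$ matrices $E$ and $M_a$, $a\in\Sigma$, where $E$ is
nilpotent. Its \emph{solution} is the unique vector $g$ of series with
\[
g=o+Eg+\sum_{a\in\Sigma}a\,M_a\,g .
\]
Thus a linear system is a weighted automaton whose $\varepsilon$-transitions
are given by $E$. Rational numbers are written as fractions in binary.

\begin{lemma}[cf.~\cite{Tzeng,KMOWW}]\label{lem_zero}
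Given a linear system with solution $g$ and a rational row vector $u$, we can
decide $ug=0$ in space polylogarithmic in the length of the input.
\end{lemma}

\section{Deterministic Pushdown Automata}\label{sec_dpda}

A \dpda is a tuple $M=(Q,\Sigma,\Gamma,\delta,q_0,Z)$ where
\begin{compactitem}
\item $Q$ is a finite set of states and $q_0\in Q$,
\item $\Sigma$ is the input alphabet,
\item $\Gamma$ is the stack alphabet and $Z\in\Gamma$,
\item $\delta$ is a finite set of rules $pX\step{a}q\gamma$ with $p,q\in Q$,
$X\in\Gamma$, $\gamma\in\Gamma^*$ and $a\in\Sigma\cup\{\varepsilon\}$.
\end{compactitem}
Each \emph{head} $pX$ has at most one rule for each
$a\in\Sigma\cup\{\varepsilon\}$. If it has a rule for $\varepsilon$, it has no
other rule. We write $n$ for the size of $M$.

A \emph{configuration} $p\alpha$ consists of a state and a stack
$\alpha\in\Gamma^*$, whose top is on the left. Its \emph{height} is $|\alpha|$.
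A rule $pX\step{a}q\gamma$ gives the steps $pX\alpha\step{a}q\gamma\alpha$. A
configuration is \emph{reachable} if some computation leads to it from $q_0Z$.
Let $\sem{C}$ be the language of words that lead from the configuration $C$ to
an empty stack. The language of $M$ is $L=\sem{q_0Z}$.

Acceptance by empty stack is no restriction. From a \dpda that accepts $K$ by
final states, the textbook construction gives a \dpda that accepts $K\$$ by
empty stack, where $\$$ is a new end marker~\cite[Chapter~10]{HopcroftUllman}.
The construction takes polynomial time, and $K$ is regular if and only if
$K\$$ is.

By determinism, $\sem{C}=u^{-1}L$ whenever $C$ is reached by reading $u$. Hence
the languages of reachable configurations are residuals of $L$, and every
non-empty residual is of this form.

Let $[pXq]$ be the language of words that lead from $pX$ to the state $q$ with
empty stack. An accepted word has only one accepting computation. Cutting this
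computation at the first moment when the stack is $\alpha$ gives the identity
of series
\begin{equation}\label{eq_stack}
\sem{pX\alpha}=\sum_{q\in Q}[pXq]\,\sem{q\alpha}.
\end{equation}
The usual translation into a context-free grammar decides in polynomial time
whether $[pXq]$ is empty and whether it contains $\varepsilon$.

Let $o(C)$ be the constant term of $\sem{C}$. For $a\in\Sigma$, let $C\cdot a$
be the configuration reached from $C$ by $\varepsilon$-steps followed by one
$a$-step, if there is one. Then
\begin{equation}\label{eq_step}
\sem{C}=o(C)+\sum_{a\in\Sigma}a\,\sem{C\cdot a}.
\end{equation}
Here and below, terms with undefined $C\cdot a$ are omitted.

\begin{lemma}\label{lem_step}
There is a number $m$, polynomial in $n$, such that the height of $C\cdot a$
exceeds that of $C$ by at most $m$. We can compute $o(C)$ and $C\cdot a$ in
space polynomial in $n$ and the height of $C$.
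\end{lemma}

\begin{example}\label{ex_running}
Let $M_1$ start in $pZ$ and have the following rules, for $Y\in\{X,Z\}$:
\[
\begin{array}{lll}
pY\step{a}pXY, & pY\step{\#}qY, & qX\step{b}q,\\[2pt]
qZ\step{b}qZ, & qY\step{\$}r, & rY\step{\varepsilon}r.
\end{array}
\]
It counts the letters $a$ on its stack, yet it accepts the regular language
$a^*\#b^*\$$. We have $[qXq]=b$, $[qXr]=\$$ and $[rXr]=1$. Let $M_2$ be $M_1$
without the rule $qX\step{\$}r$. It accepts $\{a^i\#b^j\$\mid i\leq j\}$, which
is not regular.
\end{example}

\subsection{Linear Form of Stacks}

By~\eqref{eq_stack}, pushing a symbol acts linearly on the series of the
configurations. Regularity of $L$ only constrains the reachable
configurations, so we combine this action with an automaton that recognizes
them.

In polynomial time one can construct a nondeterministic finite automaton
$\mathcal A$ over $\Gamma$, without $\varepsilon$-transitions and with a state
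set $S\supseteq Q$, such that $p\alpha$ is reachable if and only if
$\mathcal A$ accepts $\alpha$ from $p$~\cite{EHRS}. Let $T_X(s,s')$ be $1$ if
$\mathcal A$ has an $X$-transition from $s$ to $s'$, and $0$ otherwise. Let
$w_s(\alpha)$ be the number of accepting paths for $\alpha$ from $s$.

The set $P\subseteq Q\times S$ of \emph{live pairs} is the least set such that
\begin{compactitem}
\item $(p,p)\in P$ for all $p\in Q$, and
\item if $(q,s)\in P$, $T_X(s,s')=1$ and $[qXq']\neq\emptyset$, then
$(q',s')\in P$.
\end{compactitem}
Its size $d=|P|$ is polynomial in $n$. For a stack $\alpha$ and a symbol $X$,
we define a column vector $F(\alpha)$ and a square matrix $\rho(X)$, both
indexed by $P$:
\[
F_{q,s}(\alpha)=w_s(\alpha)\,\sem{q\alpha},
\qquad
\rho(X)_{(q,s),(q',s')}=T_X(s,s')\,[qXq'].
\]
We extend $F$ to a linear map on $\Pol$, and $\rho$ to an algebra morphism on
$\Pol$.

\begin{lemma}\label{lem_linear}
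If $(q,s)\in P$ and $w_s(\alpha)>0$, then $q\alpha$ is reachable. Moreover,
$F(xy)=\rho(x)F(y)$ for all $x,y\in\Pol$.
\end{lemma}

Let $\eta(x)$ be the matrix of constant terms of $\rho(x)$. Then $\eta$ is an
algebra morphism from $\Pol$ to the rational $d\times d$ matrices. It depends
only on $\mathcal A$ and on the $\varepsilon$-computations of $M$. Its kernel
\[
I=\{x\in\Pol\mid\eta(x)=0\}
\]
is a two-sided ideal.

Every factor from $I$ raises the order of a vector by at least one. If $L$ is
regular, the series in question lie in a space of finite dimension, where
non-zero elements have bounded order. So some power of $I$ is mapped to zero.
Counting dimensions over the division ring $D$ shows that the exponent $d$ is
enough, however many residuals $L$ has.

\begin{theorem}\label{thm_nilpotent}
If $L$ is regular, then $F(x)=0$ for all $x\in I^d$.
\end{theorem}

\begin{example}
In Example~\ref{ex_running}, erasing $XX$ silently has the same effect as
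erasing $X$ silently. For the natural choice of $\mathcal A$, this gives
$XX-X\in I$. In $M_1$, all configurations $qX^iZ$ have the series $b^*\$$. In
$M_2$ we have $\sem{qX^iZ}=b^ib^*\$$. Thus the $(q,q)$-entry of
$F((XX-X)^kZ)$ is $(bb-b)^k\,b^*\$$. Its order grows with $k$, but it never
becomes zero.
\end{example}

\section{Partial Normal Form}\label{sec_PNF}

A full normal form would choose one stack for every residual, and there can be
doubly exponentially many residuals. We only impose the relations of
Theorem~\ref{thm_nilpotent}. They bound the height of the stacks, and we make
no attempt to identify equivalent stacks below that height. Put
\[
\ell=d^2,\qquad h=d\ell=d^3 .
\]

\begin{definition}
A stack or a configuration is \emph{short} if its height is less than $h$, and
\emph{long} otherwise. An element of $\Pol$ is in \emph{partial normal form} if
it is a linear combination of short stacks.
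\end{definition}

\subsection{Eliminating Long Stacks}

The image of $\eta$ has dimension at most $\ell$. Modulo $I$, every block of
$\ell$ stack symbols can therefore be shortened.

\begin{lemma}\label{lem_basis}
We can compute in polynomial time a set $B$ of at most $\ell$ words, each of
length less than $\ell$, whose images form a basis of $\eta(\Pol)$. For
$\beta\in\Gamma^\ell$, the linear combination $\overline\beta$ of words of $B$
with $\beta-\overline\beta\in I$ can be computed in polynomial time. Its
coefficients have a common denominator of polynomial length that does not
depend on $\beta$.
\end{lemma}

Replacing a single block $\beta$ by $\overline\beta$ may change the series.
Theorem~\ref{thm_nilpotent} tells us to treat $d$ blocks at once.

\begin{algo}\label{algo_reduce}
Let $\alpha$ be a long stack.
\begin{compactitem}
\item Write $\alpha=\gamma\beta$ with $|\beta|=h$, and cut $\beta$ into blocks
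$\beta_1,\dots,\beta_d$ of length $\ell$.
\item Let $\tau(\beta)=(\beta_1-\overline{\beta_1})\cdots
(\beta_d-\overline{\beta_d})$.
\item Return $\red(\alpha)=\alpha-\gamma\,\tau(\beta)$.
\end{compactitem}
\end{algo}

The product $\tau(\beta)$ lies in $I^d$. Its only term of length $h$ is $\beta$,
with coefficient $1$, and all other terms are shorter. So $\red(\alpha)$ is a
combination of stacks shorter than $\alpha$, and repeated application leads to
a partial normal form. By Lemma~\ref{lem_linear}, the error made in one
application is
\begin{equation}\label{eq_error}
F(\alpha)-F(\red(\alpha))=\rho(\gamma)\,F(\tau(\beta)).
\end{equation}
Regularity means exactly that these errors vanish.

\begin{theorem}\label{thm_char}
The language $L$ is regular if and only if $F(\tau(\beta))=0$ for all
$\beta\in\Gamma^h$. In that case every residual of $L$ is a rational linear
combination of the series of short configurations.
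\end{theorem}

\begin{corollary}\label{cor_rank}
If $L$ is regular, its residuals span a space of dimension $2^{n^{O(1)}}$, and
any two distinct residuals differ on a word of length $2^{n^{O(1)}}$.
\end{corollary}

Both bounds have to be exponential, as the language $\{a^{2^k}\}$ has a \dpda
with $O(k)$ rules.

\subsection{Simulating with Short Stacks}

The identities in Theorem~\ref{thm_char} cannot be tested directly. They are
linear relations between arbitrary \dpda languages, and we do not yet know that
these languages are regular. We therefore simulate $M$ as if the identities
held. Whenever the stack becomes long, we reduce it.

\begin{algo}\label{algo_system}
We build a linear system with an unknown $g(C)$ for every reachable
configuration $C$ of height at most $h+m$, and an unknown $g^+(C)$ for every
reachable configuration of height at most $h$.
\begin{compactitem}
\item If $C$ is short, we add the equation
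\[
g(C)=o(C)+\sum_{a\in\Sigma}a\,g(C\cdot a).
\]
\item If $C=p\alpha$ is long and
$\red(\alpha)=\sum_{\alpha'}\lambda_{\alpha'}\alpha'$, we add the equation
\[
g(C)=\sum_{\alpha':\,w_p(\alpha')>0}
\lambda_{\alpha'}\,\frac{w_p(\alpha')}{w_p(\alpha)}\;g(p\alpha').
\]
\item For every unknown $g^+(C)$ we add the equation
\[
g^+(C)=o(C)+\sum_{a\in\Sigma}a\,g(C\cdot a).
\]
\end{compactitem}
\end{algo}

We have $w_p(\alpha)>0$ because $p\alpha$ is reachable. All configurations on
the right-hand sides are reachable, and their height is at most $h+m$ by
Lemma~\ref{lem_step}. Equations of the second kind lead to strictly lower
configurations, so the matrix $E$ of the system is nilpotent. From now on
$g(C)$ and $g^+(C)$ denote the entries of the solution.

Let
\[
\mu=\min\{\ord F(\tau(\beta))\mid\beta\in\Gamma^h\}.
\]
By Theorem~\ref{thm_char}, $L$ is regular if and only if $\mu=\infty$. The
simulation is correct on all words shorter than $\mu$. Since $g^+$ starts with
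a true step of $M$, it is correct for one more letter.

\begin{lemma}\label{lem_approx}
For all unknowns of the system, $\ord(g(C)-\sem{C})\geq\mu$ and
$\ord(g^+(C)-\sem{C})\geq\mu+1$.
\end{lemma}

This extra letter is enough to expose a failing identity. For
$\beta\in\Gamma^h$ with $\tau(\beta)=\sum_\alpha\kappa_\alpha\alpha$ and for a
live pair $(q,s)$, we define the \emph{test series}
\[
t_{q,s,\beta}=\sum_{\alpha:\,w_s(\alpha)>0}
\kappa_\alpha\,w_s(\alpha)\,g^+(q\alpha).
\]
The configurations $q\alpha$ in this sum have height at most $h$, and they are
reachable by Lemma~\ref{lem_linear}.

\begin{theorem}\label{thm_test}
The language $L$ is regular if and only if all test series are zero.
\end{theorem}

No bound on $\mu$ is needed here. The test series come from a finite linear
system, so we can compare them with zero on all words at once.

\begin{example}
To keep the numbers small, suppose that the only reduction in
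Example~\ref{ex_running} replaces $XXZ$ by $XZ$. In $M_1$ we get
$g^+(qXXZ)=g^+(qXZ)=b^*\$$, so the test for the state $q$ succeeds. In $M_2$ we
get $g^+(qXZ)=bb^*\$$ and $g^+(qXXZ)=b\,g(qXZ)=bbb^*\$$. The test series is
$-b\$$, and the test fails.
\end{example}

\subsection{Testing Regularity in Polynomial Space}

The linear system has exponential size, but it does not have to be stored.

\begin{lemma}\label{lem_space}
Given $M$, a live pair $(q,s)$ and a word $\beta\in\Gamma^h$, we can decide
$t_{q,s,\beta}=0$ in space polynomial in $n$.
\end{lemma}

The complete procedure is as follows.
\begin{compactenum}
\item Compute the automaton $\mathcal A$, the live pairs and the matrices
$\eta(X)$.
\item Compute the set $B$ of Lemma~\ref{lem_basis}.
\item Run through all live pairs $(q,s)$ and all $\beta\in\Gamma^h$, and test
$t_{q,s,\beta}=0$ in the same working space.
\item Answer that $L$ is regular if and only if all tests succeed.
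\end{compactenum}
The first two steps take polynomial time. Theorem~\ref{thm_test} and
Lemma~\ref{lem_space} now give the main result.

\begin{theorem}\label{thm_main}
Regularity of the language of a \dpda is decidable in polynomial space.
\end{theorem}

\begin{corollary}\label{cor_equiv}
Deciding whether two \dpdas accept one and the same regular language reduces in
polynomial time to the regularity problem. In particular, equivalence of two
\dpdas is decidable in polynomial space when one of them accepts a regular
language.
\end{corollary}

\section{Conclusion}

The regularity problem for \dpdas drops from doubly exponential time to
polynomial space. The proof has two parts. First, the stacks of a \dpda with a
regular language satisfy linear relations of polynomial height. These
relations are determined by the silent computations and the set of reachable
configurations alone. Second, the relations can be verified inside the finite
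system that they define, because one true step of the automaton improves the
precision of that system by one letter.

The exact complexity between \textsc{P} and \textsc{Pspace} remains open. By
Corollary~\ref{cor_equiv}, a better upper bound would also apply to the
equivalence of \dpdas with finite languages. That problem includes, through
path languages, the equality of trees given by non-linear straight-line tree
grammars. We know of no bound below \textsc{Pspace} even
there~\cite{BLM,Lohrey}. Another question is whether linear combinations of
stacks can help with the equivalence of arbitrary \dpdas.

\appendix

\section{Proof of Lemma~\ref{lem_division}}
\begin{lem}
The $\QQ$-algebra $\Ser$ is a subalgebra of a division ring $D$.
\end{lem}
\begin{proof}
Let $K$ be the field of rational functions over $\QQ$ in commuting variables
$\xi_{a,i}$, for $a\in\Sigma$ and $i\in\mathbb Z$. Let $\theta$ be its
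automorphism with $\theta(\xi_{a,i})=\xi_{a,i+1}$. The twisted Laurent series
$\sum_{k\geq k_0}c_kt^k$ with $c_k\in K$, multiplied according to
$tc=\theta(c)t$, form a division ring $D$~\cite[\S1]{Lam}. The rationals are
central in $D$.

Send the word $a_1\cdots a_k$ to
$\xi_{a_1,0}\,\xi_{a_2,1}\cdots\xi_{a_k,k-1}\,t^k$. This map turns
concatenation into multiplication. There are only finitely many words of each
length, so it extends to an algebra morphism on $\Ser$. Distinct words of the
same length give distinct monomials, so the morphism is injective.
\end{proof}

\section{Proof of Lemma~\ref{lem_zero}}
\begin{lem}
Given a linear system with solution $g$ and a rational row vector $u$, we can
decide $ug=0$ in space polylogarithmic in the length of the input.
\end{lem}
\begin{proof}
Since $E$ is nilpotent, $E^*=\sum_{k<N}E^k$ is the inverse of $1-E$. Put
$v=E^*o$ and $H_a=E^*M_a$. The system is equivalent to
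$g=v+\sum_a a\,H_a\,g$. So it has a unique solution, and the coefficient of
$z=a_1\cdots a_k$ in $ug$ is $uH_zv$, where $H_z=H_{a_1}\cdots H_{a_k}$.

The subspaces of $\QQ^N$ spanned by the vectors $H_zv$ with $|z|\leq k$
increase with $k$. Once two consecutive ones agree, the sequence is constant.
Thus $ug=0$ if and only if $uH_zv=0$ for all $|z|<N$. This holds if and only if
the sum of squares
\[
\sum_{|z|<N}(uH_zv)^2
=\sum_{k<N}(u\otimes u)\Bigl(\sum_{a\in\Sigma}H_a\otimes H_a\Bigr)^{k}
(v\otimes v)
\]
is zero.

The product of all denominators in the input is a common denominator of
polynomial length. After scaling by its powers, the expression is evaluated by
a constant number of rounds of iterated sums and products of integers and
integer matrices. These operations are in uniform $\mathrm{NC}^2$~\cite{Cook},
and hence computable in polylogarithmic space~\cite{Borodin}.
\end{proof}

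\section{Proof of Lemma~\ref{lem_step}}
\begin{lem}
There is a number $m$, polynomial in $n$, such that the height of $C\cdot a$
exceeds that of $C$ by at most $m$. We can compute $o(C)$ and $C\cdot a$ in
space polynomial in $n$ and the height of $C$.
\end{lem}
\begin{proof}
Let $j\geq1$ bound the length of the stack words in the rules. Suppose that a
finite sequence of $\varepsilon$-steps from $C$ raises the height by more than
$|Q||\Gamma|j$. Call a moment \emph{low} if no later configuration of the
sequence has a smaller height. The height at the first low moment is at most
that of $C$, and the last moment is low. From one low moment to the next, the
height grows by at most $j$.

So there are more than $|Q||\Gamma|$ low moments, and two of them have the same
head. The steps between these two do not inspect the stack below that head.
They therefore repeat forever. In this case $o(C)=0$ and $C\cdot a$ is
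undefined. Hence $m=(|Q||\Gamma|+1)j$ has the required property.

To compute $o(C)$ and $C\cdot a$, simulate the $\varepsilon$-steps from $C$.
The computation diverges if it exceeds the above height, or if it makes more
steps than there are configurations within that height. Both conditions can be
checked in polynomial space.
\end{proof}

\section{Proof of Lemma~\ref{lem_linear}}
\begin{lem}
If $(q,s)\in P$ and $w_s(\alpha)>0$, then $q\alpha$ is reachable. Moreover,
$F(xy)=\rho(x)F(y)$ for all $x,y\in\Pol$.
\end{lem}
\begin{proof}
We prove the first claim by induction on the definition of $P$. For the pairs
$(p,p)$ it is the defining property of $\mathcal A$. Suppose it holds for
$(q,s)$, and let $T_X(s,s')=1$, $[qXq']\neq\emptyset$ and $w_{s'}(\alpha)>0$.
Then $w_s(X\alpha)>0$, so $qX\alpha$ is reachable. Any word of $[qXq']$ leads
from there to $q'\alpha$.

For the second claim, let $(q,s)\in P$. We have
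$w_s(X\alpha)=\sum_{s'}T_X(s,s')\,w_{s'}(\alpha)$. Together
with~\eqref{eq_stack}, this gives
\[
F_{q,s}(X\alpha)=\sum_{q'\in Q,\ s'\in S}
T_X(s,s')\,[qXq']\;w_{s'}(\alpha)\,\sem{q'\alpha}.
\]
A term can be non-zero only if $(q',s')\in P$. So
$F(X\alpha)=\rho(X)F(\alpha)$. The general case follows by induction on the
length of words and by linearity.
\end{proof}

\section{Proof of Theorem~\ref{thm_nilpotent}}
\begin{thm}
If $L$ is regular, then $F(x)=0$ for all $x\in I^d$.
\end{thm}
\begin{proof}
Let $V$ be the rational vector space spanned by the residuals of $L$. It has
finite dimension. By Lemma~\ref{lem_linear}, every entry of $F(\alpha)$ is zero
or an integer multiple of a residual. So all entries of $F(x)$ lie in $V$, for
every $x\in\Pol$.

The subspaces $V_k=\{f\in V\mid\ord f\geq k\}$ decrease, and their intersection
is $\{0\}$. Since $V$ has finite dimension, $V_N=\{0\}$ for some $N$. For
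$x\in I$ we have $\ord\rho(x)\geq1$. Hence every $x\in I^N$ satisfies
$\ord F(x)=\ord(\rho(x)F(\varepsilon))\geq N$, and so $F(x)=0$.

It remains to lower the exponent from $N$ to $d$. We use the classical argument
that bounds the index of a nilpotent set of matrices. By
Lemma~\ref{lem_division} we can regard the vectors $F(x)$ as elements of $D^d$.
This is a \emph{right} vector space of dimension $d$ over $D$. The matrices
$\rho(x)$ act on it from the left, so they are $D$-linear maps. Let $U_k$ be
the right subspace spanned by $\{F(x)\mid x\in I^k\}$.

We have $U_{k+1}\subseteq U_k$, because $I^{k+1}\subseteq I^k$. The ideal
$I^{k+1}$ is spanned by the products $xy$ with $x\in I$ and $y\in I^k$, and
$F(xy)=\rho(x)F(y)$. Therefore
\[
U_{k+1}=\sum_{x\in I}\rho(x)\,U_k .
\]
It follows that if $U_{k+1}=U_k$, then all later spaces equal $U_k$. Since
$U_N=\{0\}$, the chain decreases strictly until it reaches $\{0\}$. As
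$\dim U_0\leq d$, we get $U_d=\{0\}$.
\end{proof}

\section{Proof of Lemma~\ref{lem_basis}}
\begin{lem}
We can compute in polynomial time a set $B$ of at most $\ell$ words, each of
length less than $\ell$, whose images form a basis of $\eta(\Pol)$. For
$\beta\in\Gamma^\ell$, the linear combination $\overline\beta$ of words of $B$
with $\beta-\overline\beta\in I$ can be computed in polynomial time. Its
coefficients have a common denominator of polynomial length that does not
depend on $\beta$.
\end{lem}
\begin{proof}
Start with $B=\{\varepsilon\}$. As long as there are $\gamma\in B$ and
$X\in\Gamma$ such that $\eta(X\gamma)$ is not in the span of $\eta(B)$, add
$X\gamma$ to $B$. The images of the words of $B$ stay linearly independent, so
$|B|\leq d^2=\ell$. The set $B$ is closed under suffixes, so its words have
length less than $\ell$. At the end, the span of $\eta(B)$ contains the
identity and is closed under left multiplication by every $\eta(X)$. It is
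therefore all of $\eta(\Pol)$.

The matrices $\eta(X)$ have entries $0$ and $1$. For $|\gamma|\leq\ell$, the
entries of $\eta(\gamma)$ are thus integers of size at most $d^\ell$. All rank
tests, and the coordinates of $\eta(\beta)$ in the basis, are obtained by
Gaussian elimination in polynomial time. Write the basis matrices as the
columns of one integer matrix, and fix a non-zero maximal minor $\Delta$ of it.
By Cramer's rule, $\Delta$ is a common denominator of all these coordinates.
\end{proof}

\section{Proof of Theorem~\ref{thm_char}}
\begin{thm}
The language $L$ is regular if and only if $F(\tau(\beta))=0$ for all
$\beta\in\Gamma^h$. In that case every residual of $L$ is a rational linear
combination of the series of short configurations.
\end{thm}
\begin{proof}
If $L$ is regular, then $F(\tau(\beta))=0$ by Theorem~\ref{thm_nilpotent},
since $\tau(\beta)\in I^d$.

Conversely, suppose that $F(\tau(\beta))=0$ for all $\beta\in\Gamma^h$.
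By~\eqref{eq_error}, $F(\alpha)=F(\red(\alpha))$ for every long stack $\alpha$.
By induction on the height, every $F(\alpha)$ is a rational linear combination
of the vectors $F(\alpha')$ with $\alpha'$ short. A non-empty residual is the
series of a reachable configuration $p\alpha$, so it equals
$F_{p,p}(\alpha)/w_p(\alpha)$. It is therefore a combination of the series
$\sem{p\alpha'}$ with $\alpha'$ short.

Hence the residuals span a space $V$ of some finite dimension $k$. The linear
forms that extract the coefficient of a word separate the elements of $V$. So
$k$ of them form a basis of the dual space, and every element of $V$ is
determined by its coefficients at $k$ fixed words. The coefficients of a
residual are $0$ or $1$. There are thus at most $2^k$ residuals, and $L$ is
regular.
\end{proof}

\section{Proof of Corollary~\ref{cor_rank}}
\begin{cor}
If $L$ is regular, its residuals span a space of dimension $2^{n^{O(1)}}$, and
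any two distinct residuals differ on a word of length $2^{n^{O(1)}}$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm_char}, the span $V$ of the residuals has dimension
$k\leq|Q|\,h\,|\Gamma|^h$. It is closed under the maps $f\mapsto a^{-1}f$,
where the coefficient of $z$ in $a^{-1}f$ is that of $az$ in $f$. Let
$V_i=\{f\in V\mid\ord f\geq i\}$. An element $f\in V$ lies in $V_{i+1}$ if and
only if its constant term is zero and $a^{-1}f\in V_i$ for all $a\in\Sigma$.
So the chain $V_i$ is constant as soon as two consecutive terms agree. Its
intersection is $\{0\}$, and hence $V_k=\{0\}$. The difference of two distinct
residuals therefore has order less than $k$.
\end{proof}

\section{Proof of Lemma~\ref{lem_approx}}
\begin{lem}
For all unknowns of the system, $\ord(g(C)-\sem{C})\geq\mu$ and
$\ord(g^+(C)-\sem{C})\geq\mu+1$.
\end{lem}
\begin{proof}
Put $e(C)=g(C)-\sem{C}$. If $C$ is short, then~\eqref{eq_step} gives
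\begin{equation}\label{eq_short}
e(C)=\sum_{a\in\Sigma}a\,e(C\cdot a).
\end{equation}
Now let $C=p\alpha$ be long, with $\alpha=\gamma\beta$, $|\beta|=h$ and
$\red(\alpha)=\sum_{\alpha'}\lambda_{\alpha'}\alpha'$. Take the $(p,p)$-entry
of~\eqref{eq_error} and divide it by $w_p(\alpha)$. The right-hand side becomes
a series $f$ with $\ord f\geq\mu$. Comparing with the equation for $g(C)$, we
obtain
\begin{equation}\label{eq_long}
e(C)=\sum_{\alpha':\,w_p(\alpha')>0}
\lambda_{\alpha'}\,\frac{w_p(\alpha')}{w_p(\alpha)}\;e(p\alpha')\;-\;f .
\end{equation}

Let $\nu$ be the least order of any $e(C)$, and suppose that $\nu<\mu$. Among
the configurations with $\ord e(C)=\nu$, choose one of least height. If it is
short, then~\eqref{eq_short} gives $\ord e(C)\geq\nu+1$. If it is long, then
every $p\alpha'$ in~\eqref{eq_long} is lower than $C$, so $e(p\alpha')$ has
order greater than $\nu$. The series $f$ also has order greater than $\nu$.
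Both cases contradict $\ord e(C)=\nu$. Hence $\nu\geq\mu$.

Finally, $g^+(C)-\sem{C}=\sum_a a\,e(C\cdot a)$ by~\eqref{eq_step}. This series
has order at least $\mu+1$.
\end{proof}

\section{Proof of Theorem~\ref{thm_test}}
\begin{thm}
The language $L$ is regular if and only if all test series are zero.
\end{thm}
\begin{proof}
Let $\tau(\beta)=\sum_\alpha\kappa_\alpha\alpha$ and $(q,s)\in P$. By the
definition of $F$,
\[
t_{q,s,\beta}-F_{q,s}(\tau(\beta))
=\sum_{\alpha:\,w_s(\alpha)>0}\kappa_\alpha\,w_s(\alpha)\,
\bigl(g^+(q\alpha)-\sem{q\alpha}\bigr).
\]
By Lemma~\ref{lem_approx}, this difference has order at least $\mu+1$.

If $L$ is regular, then $\mu=\infty$ by Theorem~\ref{thm_char}. Both the
difference and $F_{q,s}(\tau(\beta))$ are then zero, so $t_{q,s,\beta}=0$.

Conversely, suppose that all test series are zero. Then every entry of every
$F(\tau(\beta))$ has order at least $\mu+1$. By the definition of $\mu$, this
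forces $\mu=\infty$. So $L$ is regular by Theorem~\ref{thm_char}.
\end{proof}

\section{Proof of Lemma~\ref{lem_space}}
\begin{lem}
Given $M$, a live pair $(q,s)$ and a word $\beta\in\Gamma^h$, we can decide
$t_{q,s,\beta}=0$ in space polynomial in $n$.
\end{lem}
\begin{proof}
The series $t_{q,s,\beta}$ is a rational row vector applied to the solution of
the system of Algorithm~\ref{algo_system}. We first show that the system and
this row vector can be written out by a machine with polynomial working space.

The unknowns are indexed by configurations of polynomial height. For these,
the numbers $w_s(\alpha)$ are obtained from products of the matrices $T_X$ in
polynomial time. They also tell us which configurations are reachable. The
values $o(C)$ and $C\cdot a$ are computed by Lemma~\ref{lem_step}.

It remains to compute the coefficient of a given word in a product
$\tau(\beta')$, where $\beta'\in\Gamma^h$. The product has $d$ factors with at
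most $\ell+1$ terms each. By Lemma~\ref{lem_basis}, all their coefficients have
polynomial length and a common denominator $\Delta$. We run through the at most
$(\ell+1)^d$ choices of one term per factor. For the choices that spell the
given word, we add up the numerators over the denominator $\Delta^d$. This
takes polynomial space. It gives the coefficients $\kappa_\alpha$ and
$\lambda_{\alpha'}$, and thus all entries of the system and of the row vector.

The description written in this way has length $2^{n^{O(1)}}$. We run the
algorithm of Lemma~\ref{lem_zero} on it, and recompute each input symbol when
it is needed. Space that is polylogarithmic in $2^{n^{O(1)}}$ is polynomial
in $n$.
\end{proof}

\section{Proof of Corollary~\ref{cor_equiv}}
\begin{cor}
Deciding whether two \dpdas accept one and the same regular language reduces in
polynomial time to the regularity problem. In particular, equivalence of two
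\dpdas is decidable in polynomial space when one of them accepts a regular
language.
\end{cor}
\begin{proof}
Let the two \dpdas accept $L_1$ and $L_2$, and let $a$, $b$, $\#$ be new
letters. Consider
\[
K=\{a^ib^j\#z\mid i=j,\ z\in L_1\}\cup\{a^ib^j\#z\mid i\neq j,\ z\in L_2\}.
\]
A \dpda for $K$ compares $i$ and $j$ on its stack, reads $\#$, removes what is
left of the counter, and starts the appropriate automaton. It can be built in
polynomial time.

If $L_1=L_2$ and this language is regular, then $K=a^*b^*\#L_1$ is regular.
Conversely, let $K$ be regular. Then its residual $\#^{-1}K=L_1$ is regular.
Suppose that some word $z$ lies in exactly one of $L_1$ and $L_2$. The right
quotient of $K$ by $\#z$ is then $\{a^ib^j\mid i=j\}$ or
$\{a^ib^j\mid i\neq j\}$. Neither is regular, a contradiction. So $L_1=L_2$.
The space bound follows from Theorem~\ref{thm_main}.
\end{proof}

\end{document}
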